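\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\upd}{\mathrm d}
\newcommand{\ii}{\mathrm i}

\begin{document}

\title{The probability that a random integer polynomial is reducible}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider polynomials of degree $n$ whose coefficients are independent integers with a common non-degenerate law. When the law has finite support, we prove unconditionally that there is at most one irreducible factor other than $x$ and the cyclotomic polynomials, except with probability $\exp(-cn(\log\log n/\log n)^3)$. The bound $\exp(-c\sqrt n/\log n)$ was known under the Riemann hypothesis for Dedekind zeta functions. Our bound can be improved to $e^{-cn}$ for all such laws if and only if Lehmer's conjecture is true. As a consequence, the probability of reducibility is determined up to any power of $n$ by cyclotomic factors of bounded degree. For $0/1$ coefficients it equals $\sqrt{2/(\pi n)}+O(1/n)$, as conjectured. We also treat unbounded laws, uniform laws of arbitrary height, and polynomials in which only a positive proportion of the coefficients is random. The proof uses the logarithmic potential of the roots to show that the star body of Mahler measure $o(\sqrt n)$ contains only $e^{o(n)}$ integer points.
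\end{abstract}

\subjclass[2020]{11R09, 11R06, 11C08, 60C05}

\maketitle

\section{Introduction}

We study the factorization over $\Q$ of a random polynomial
\begin{equation}
\label{model}
f(x)=\xi_0+\xi_1x+\cdots+\xi_nx^n, \qquad \xi_j\in\Z,
\end{equation}
of large degree. Such a polynomial vanishes at $0$ when $\xi_0=0$, and for many laws it vanishes at $1$ or $-1$ with probability of order $n^{-1/2}$. Other roots of unity occur with probabilities that are smaller powers of $n$. It has long been expected that all remaining causes of reducibility are negligible in comparison. We prove this, with a bound that is as close to exponential as present knowledge of Lehmer's problem allows.

\subsection{Irreducibility of Random Polynomials}

The basic example has $\xi_0=\xi_n=1$ and the other coefficients uniform on $\{0,1\}$. Odlyzko and Poonen \cite{OP} conjectured that $f$ is then irreducible with probability tending to $1$. Konyagin \cite{Kon} proved that this probability is at least $c/\log n$, and conjectured that almost all reducible $0/1$ polynomials are divisible by $x+1$. Experiments led the authors of \cite{Borst} to propose that, quite generally, reducibility is governed by the possible factors of lowest degree.

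Bary-Soroker and Kozma \cite{BK} proved irreducibility with probability tending to $1$ for the uniform law on $\{1,\ldots,H\}$ when $H$ has four distinct prime factors. Bary-Soroker, Koukoulopoulos and Kozma \cite{BKK} obtained probability $1-n^{-c}$ for uniform laws on at least $35$ consecutive integers, and a positive lower bound for every non-degenerate law of finite support. Coefficients $\pm1$ are treated for special degrees in \cite{BHKP}. These arguments rest on reduction modulo a few primes.

The most precise result that we know of is conditional. Assuming the Riemann hypothesis for Dedekind zeta functions, Breuillard and Varj\'u \cite{BV19} showed for a class of laws including those of finite support that $f$ is an irreducible polynomial times a power of $x$ and cyclotomic factors, except with probability $\exp(-c\sqrt n/\log n)$. They deduced the conjectured asymptotics in the $0/1$ case. Below we remove the hypothesis and improve the exponent from $\sqrt n/\log n$ to $n(\log\log n/\log n)^3$. The papers \cite{BK,BKK,BV19} also give information on Galois groups, which our method does not.

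\subsection{Mahler Measure and Its Star Bodies}

For $g(x)=a\prod_i(x-\alpha_i)\in\C[x]$, put
\[
M(g):=|a|\prod_i\max\{1,|\alpha_i|\}=\exp\left(\frac1{2\pi}\int_0^{2\pi}\log|g(e^{\ii\theta})|\,\upd\theta\right).
\]
This function is multiplicative, and $|a|\leq M(g)\leq\|g\|_2$, where $\|g\|_2$ is the Euclidean norm of the coefficient vector.

We call $g\in\Z[x]$ \emph{prime} if it is non-constant, irreducible in $\Z[x]$, and has positive leading coefficient. By Kronecker's theorem, the only primes with $M(g)=1$ are $x$ and the cyclotomic polynomials $\Phi_m$. All other primes will be called \emph{nontrivial}. Set
\[
\ell_n:=\min\big(\{1\}\cup\{\log M(g):\ g\text{ a nontrivial prime},\ \deg g\leq n\}\big).
\]
Lehmer's conjecture says that $\inf_n\ell_n>0$. Dobrowolski's theorem \cite{Dob} gives, for an absolute constant $c>0$,
\begin{equation}
\label{dob}
\ell_n\geq c\left(\frac{\log\log n}{\log n}\right)^3,\qquad n\geq3.
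\end{equation}

Let $N(d,T)$ be the number of non-zero $g\in\Z[x]$ with $\deg g\leq d$ and $M(g)\leq T$. Dubickas and Konyagin \cite{DK} proved that $N(d,T)\leq T^{(1+o(1))d}$ as $d\to\infty$ for $T\geq 2$. A subexponential bound for polynomials whose measure \emph{equals} a given integer below $d^{1/2-\varepsilon}$ is due to Dubickas \cite{Dub}. Konyagin \cite{Kon} excluded factors of $f$ by a union bound over the polynomials of small measure, and with an estimate of the form $T^d$ this reaches only factors of degree $O(n/\log n)$.

To go further we work with the roots, as in the work of Sinclair and Yattselev \cite{SY} on Mahler ensembles, which builds on that of Chern and Vaaler \cite{CV}. There a star body of Mahler measure is examined in root coordinates. A polynomial becomes a system of charges, $\log|g|$ becomes their potential, and $\log M(g)$ is the average of that potential against an equilibrium measure. In these coordinates the volume can be computed. For $\{M\leq T\}$ it is $e^{O(d)}(T/\sqrt d)^{d+1}$ \cite{CV}, as for a Euclidean ball of radius $T$, although the body contains polynomials with exponentially large coefficients.

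We need a discrete counterpart of this computation, and we do not use the Pfaffian formulas of \cite{SY}. We show that the charges produce only $e^{\varepsilon d}$ essentially different potentials. Each potential confines $g$ to an ellipsoid, and the number of integer points in it is controlled by the equilibrium average alone.

The application is then short. If $f$ has bounded coefficients and two nontrivial factors, one of them has measure $O(n^{1/4})$ by multiplicativity. There are only $e^{o(n)}$ such polynomials of degree at most $n$. Apart from those of measure close to $1$, each divides $f$ with exponentially small probability.

\subsection{Gaussian Sums over Lattices}

Integer points will be counted with Gaussian weights, as in \cite{MO}. Put
\[
\vartheta(\lambda):=\sum_{a\in\Z}e^{-\lambda a^2},\qquad\lambda>0.
\]
This function decreases to $1$ and satisfies $\vartheta(\lambda)\leq1+\sqrt{\pi/\lambda}$. The following fact is standard.

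\begin{lemma}
\label{lem:theta}
Let $b_1,\ldots,b_r$ be vectors in a Euclidean space, each at distance at least $\rho>0$ from the span of the preceding ones. Then, for every vector $y$ and every $\lambda>0$,
\[
\sum_{a\in\Z^r}\exp\Big(-\lambda\Big\|y+\sum_ia_ib_i\Big\|^2\Big)\leq\vartheta(\lambda\rho^2)^r.
\]
\end{lemma}
\begin{proof}
Projecting on the Gram--Schmidt vectors gives $\|y+\sum_i a_ib_i\|^2\geq\rho^2\sum_i(a_i+y_i)^2$, where $y_i$ depends only on $y$ and $a_{i+1},\ldots,a_r$. By Poisson summation, the periodic function $s\mapsto\sum_ae^{-\lambda\rho^2(a+s)^2}$ has positive Fourier coefficients, so it is largest at $s=0$. Now sum over $a_1$, then over $a_2$, and so on.
\end{proof}

\section{Main Results}

From now on $\eta\in(0,1/2]$ is fixed. We say that the polynomial \eqref{model} is \emph{$\eta$-random} if there is a set $J\subset\{0,\ldots,n\}$ such that the coefficients $\xi_j$, $j\in J$, are independent with a common law $\mu$, where
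\begin{equation}
\label{assume}
|J|\geq\eta n\qquad\text{and}\qquad\max_{a\in\Z}\mu(\{a\})\leq1-\eta,
\end{equation}
and the remaining coefficients are jointly independent of these. The remaining coefficients may in particular be deterministic, and $\mu$ may depend on $n$. Unless stated otherwise, the positive constants $c,C,\delta$ depend only on $\eta$. The constants $c$ and $C$ may change from line to line.

\subsection{Integer Points in the Star Bodies}

We begin with the deterministic ingredient.

\begin{theorem}
\label{count}
There is an absolute constant $C$ such that
\begin{equation}
\label{count1}
N(d,T)\leq\big(C(1+T/\sqrt d)\big)^{d+1},\qquad d\geq1,\ T\geq1.
\end{equation}
Moreover, for every $\varepsilon>0$ there are $\delta=\delta(\varepsilon)>0$ and $d_0=d_0(\varepsilon)$ such that
\begin{equation}
\label{count2}
N\big(d,\delta\sqrt d\big)\leq e^{\varepsilon d},\qquad d\geq d_0.
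\end{equation}
\end{theorem}

Both estimates are sharp. For $T\geq\sqrt d$, the lower bound $N(d,T)\geq\frac12(T/\sqrt{d+1})^{d+1}$ of \cite{DK} matches \eqref{count1} up to a factor $e^{O(d)}$. For fixed $t\in(0,1/2)$, the exponentially many $0/1$ polynomials with $\lfloor t^2d\rfloor$ terms have measure at most $t\sqrt d$. Hence $\log N(d,T)=o(d)$ exactly when $T=o(\sqrt d)$.

\subsection{Nontrivial Factors}

The probabilistic ingredient concerns a single candidate factor.

\begin{proposition}
\label{single}
Let $f$ be $\eta$-random and let $g\neq x$ be a prime with $\deg g\leq n$. Then
\begin{equation}
\label{single1}
\PP(g\mid f)\leq\exp\Big(-c\max\big\{\deg g,\ n\min\{1,\log M(g)\}\big\}\Big).
\end{equation}
\end{proposition}

A weaker estimate of this kind appears in \cite{Kon}. The analogous lower bound for Shannon entropy was proved by Breuillard and Varj\'u \cite{BV20}, also by a comparison with Gaussians.

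Denote by $\mathcal E$ the event that $f$ is divisible by a product of two nontrivial primes, equal or not. It includes the event $f=0$. Our main result is the following.

\begin{theorem}
\label{main}
Let $f$ be $\eta$-random. Then
\begin{equation}
\label{main1}
\PP\big(g\mid f\text{ for some nontrivial prime $g$ with }M(g)\leq\delta\sqrt n\big)\leq Ce^{-cn\ell_n}.
\end{equation}
Consequently,
\begin{equation}
\label{main2}
\PP(\mathcal E)\leq Ce^{-cn\ell_n}+\PP\big(\|f\|_2>\delta^2n\big).
\end{equation}
\end{theorem}

The last term of \eqref{main2} vanishes if all the coefficients are at most $\delta^2\sqrt n/2$ in absolute value. By \eqref{dob}, we then have
\[
\PP(\mathcal E)\leq C\exp\big(-cn(\log\log n/\log n)^3\big).
\]
This remains true when, say, $99\%$ of the coefficients are prescribed in advance within the same bound. Larger coefficients are permitted if their law is correspondingly spread out.

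\begin{theorem}
\label{height}
Let $f$ be $\eta$-random with $J=\{1,\ldots,n-1\}$. Suppose that, for some $H\geq1$, we have $|\xi_j|\leq H$ for all $j$ and $\max_a\mu(\{a\})\leq1/(\eta H)$. Then $\PP(\mathcal E)\leq Ce^{-cn\ell_n}$, with constants independent of $H$.
\end{theorem}

This covers the uniform laws on $\{1,\ldots,H\}$ for all $H\geq2$ and on $\{-H,\ldots,H\}$ for all $H\geq1$, with no relation between $H$ and $n$. The next statement shows that the factor $\ell_n$ cannot be dropped without solving Lehmer's problem.

\begin{proposition}
\label{lehmer}
Let $\xi_0,\ldots,\xi_n$ be independent and equal to $-1,0,1$ with probabilities $\frac14,\frac12,\frac14$. Then $\PP(\mathcal E)\leq Ce^{-cn}$ holds for some $c,C>0$ and all $n$ if and only if Lehmer's conjecture is true.
\end{proposition}

\subsection{The Probability of Reducibility}

Let $\varphi$ be Euler's function. Denote by $p_k$ the probability that $\Phi_m\mid f$ for some $m$ with $\varphi(m)<k$. Thus $p_1=0$ and $p_2=\PP(f(1)f(-1)=0)$. Reducibility is always understood over $\Q$.

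\begin{theorem}
\label{reducible}
Let $f$ be $\eta$-random with $J=\{1,\ldots,n-1\}$ and $\xi_0\xi_n\neq0$. For every $k\geq1$ there is a constant $C_k=C_k(\eta)$ such that, for $n\geq k$,
\begin{equation}
\label{red1}
0\leq\PP(f\text{ is reducible})-p_k\leq\PP(\mathcal E)+C_kn^{-k/2}.
\end{equation}
\end{theorem}

For a fixed law of finite support, or under the conditions of Theorem~\ref{height}, the right-hand side of \eqref{red1} is $O(n^{-k/2})$. Here are three special cases.

\begin{corollary}
\label{cor}
\begin{enumerate}
\item Let $\xi_0,\xi_n$ be fixed non-zero integers, and let the other coefficients be independent with a fixed law that is not a point mass. If this law has finite mean, then $f$ is irreducible with probability tending to $1$. If it has finite variance, then
\[
\PP(f\text{ is reducible})=\PP\big(f(1)f(-1)=0\big)+O(1/n).
\]
\item If $\xi_0=\xi_n=1$ and the other coefficients are independent and uniform on $\{0,1\}$, then
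\[
\PP(f\text{ is reducible})=\sqrt{2/(\pi n)}+O(1/n).
\]
\item Let all the coefficients be independent and uniform on $\{-1,1\}$. Then $f$ is reducible with probability $\sqrt{8/(\pi n)}+O(1/n)$ for odd $n$, and $O(1/n)$ for even $n$. If $n+1$ is an odd prime number, the probability is at most $Ce^{-cn\ell_n}$.
\end{enumerate}
\end{corollary}

The second part contains the conjectures of Odlyzko and Poonen and of Konyagin.

\section{Proofs}

\subsection{Proof of Theorem~\ref{count}}

We first show that a short list of functions majorizes the potentials of all systems of $d$ charges. The smoothing step uses an inequality of the kind found in \cite{BM}. The discretization is the usual piecewise polynomial approximation of functions with an integrable second derivative, compare \cite{BS}.

\begin{lemma}
\label{lem:envelope}
Let $1\leq m\leq d$ be integers. There is a set $\mathcal V$ of at most $(47d/m)^{2m}$ bounded measurable real functions on $[0,2\pi)$, each with mean zero, such that every non-zero $g\in\C[x]$ of degree at most $d$ satisfies
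\begin{equation}
\label{envelope}
|g(e^{\ii\theta})|\leq M(g)\exp\big(13d/m+v(\theta)\big),\qquad0\leq\theta<2\pi,
\end{equation}
for some $v\in\mathcal V$.
\end{lemma}
\begin{proof}
For $|z|=1$ we have $|z-\alpha|=|1-\overline\alpha z|$, and also $|z-\alpha|=|\alpha||1-z/\alpha|$ if $\alpha\neq0$. Use the first formula for the roots in the closed unit disk and the second for the others. This gives points $\beta_1,\ldots,\beta_d$ in the closed unit disk, some of them possibly zero, such that
\[
|g(z)|=M(g)\prod_{i=1}^d|1-\beta_iz|,\qquad|z|=1.
\]
Put $h:=2\pi/m$, $r:=e^{-h}$, and
\[
u(\theta):=\sum_{i=1}^d\log\big|1-r\beta_ie^{\ii\theta}\big|.
\]
The function $u$ is smooth and periodic, and has mean zero. For $|w|\leq1$,
\[
|1-rw|^2-r|1-w|^2=(1-r)(1-r|w|^2)\geq0.
\]
Since $r^{-d/2}=e^{\pi d/m}$, it follows that
\begin{equation}
\label{smooth}
|g(e^{\ii\theta})|\leq M(g)\exp\big(\pi d/m+u(\theta)\big).
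\end{equation}

If $w=r\beta_ie^{\ii\theta}$, the second derivative of $\log|1-w|$ in $\theta$ is $\operatorname{Re}\big(w/(1-w)^2\big)$. The integral of its absolute value over a period is at most
\[
\int_0^{2\pi}\frac{|w|\,\upd\theta}{|1-w|^2}=\frac{2\pi|w|}{1-|w|^2}\leq\frac\pi{\sinh h}\leq\frac\pi h.
\]
Thus $h\int_0^{2\pi}|u''|\leq\pi d$. For $j$ modulo $m$, let $I_j:=[jh,(j+1)h)$ and define the integers
\[
b_j:=\lceil u(jh)\rceil,\qquad c_j:=\left\lceil h\int_{I_j}|u''|\right\rceil,\qquad e_j:=b_{j+1}-2b_j+b_{j-1}.
\]
Then
\begin{equation}
\label{budget}
\sum_jc_j\leq\pi d+m\qquad\text{and}\qquad|e_j|\leq2+c_{j-1}+c_j.
\end{equation}
The second inequality holds because the second difference of $u$ at $jh$ is $\int_{-h}^h(h-|s|)u''(jh+s)\,\upd s$, and rounding changes it by at most $2$.

On $I_j$, let $U$ be $c_j$ plus the linear function with values $b_j$ and $b_{j+1}$ at the endpoints. On this interval $u$ differs from its own linear interpolant by at most $c_j$, and so
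\[
u\leq U\leq u+1+2c_j.
\]
By \eqref{budget}, the mean $\overline U$ of $U$ is at most $3+2\pi d/m$. Since $3+3\pi<13$, inequality \eqref{smooth} yields \eqref{envelope} with $v:=U-\overline U$.

It remains to count the functions $v$. A periodic sequence is determined by its second differences up to an additive constant, and this constant cancels in $U-\overline U$. Hence $v$ is determined by the vector $(c_j,e_j)_j\in\Z^{2m}$. By \eqref{budget}, the $\ell^1$-norm of this vector is at most $3\pi d+5m\leq15d$. The number of such vectors is at most
\[
2^{2m}\binom{15d+2m}{2m}\leq\left(\frac{17ed}m\right)^{2m}\leq\left(\frac{47d}m\right)^{2m}.\qedhere
\]
\end{proof}

Next, we count the integer polynomials that lie under one majorant.

\begin{lemma}
\label{lem:master}
For all integers $1\leq m\leq d$ and all $\lambda,T>0$,
\begin{equation}
\label{master}
N(d,T)\leq(47d/m)^{2m}\exp\big(\lambda e^{26d/m}T^2\big)\,\vartheta(\lambda)^{d+1}.
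\end{equation}
\end{lemma}
\begin{proof}
Fix $v\in\mathcal V$ and give the real polynomials of degree at most $d$ the Euclidean norm
\[
\|p\|_v^2:=\frac1{2\pi}\int_0^{2\pi}|p(e^{\ii\theta})|^2e^{-2v(\theta)}\,\upd\theta.
\]
As $v$ has mean zero, Jensen's inequality gives $\|p\|_v\geq M(p)$, which is at least $1$ for monic $p$. Therefore each $x^k$ is at distance at least $1$ from the span of $1,\ldots,x^{k-1}$. By Lemma~\ref{lem:theta}, the sum of $e^{-\lambda\|g\|_v^2}$ over all integer polynomials of degree at most $d$ is at most $\vartheta(\lambda)^{d+1}$.

If $M(g)\leq T$ and \eqref{envelope} holds for this $v$, then $\|g\|_v^2\leq e^{26d/m}T^2$. So there are at most $\exp(\lambda e^{26d/m}T^2)\vartheta(\lambda)^{d+1}$ such $g$. Summing over $v\in\mathcal V$ proves the claim.
\end{proof}

\begin{lemma}
Estimates \eqref{count1} and \eqref{count2} hold.
\end{lemma}
\begin{proof}
For \eqref{count1}, take $m=d$ and $\lambda=d/T^2$ in \eqref{master}, and use $\vartheta(\lambda)\leq1+\sqrt{\pi/\lambda}$.

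For \eqref{count2}, choose $\kappa\in(0,1/2)$, then $\lambda$, and then $\delta$, so that
\[
4\kappa\log(47/\kappa)\leq\varepsilon/3,\qquad2\log\vartheta(\lambda)\leq\varepsilon/3,\qquad\lambda e^{26/\kappa}\delta^2\leq\varepsilon/3.
\]
For $d\geq1/\kappa$ put $m=\lceil\kappa d\rceil$, so that $\kappa d\leq m\leq2\kappa d$. With $T=\delta\sqrt d$, each of the three factors in \eqref{master} is at most $e^{\varepsilon d/3}$.
\end{proof}

\subsection{Proof of Proposition~\ref{single}}

Let $d:=\deg g$, let $\alpha\neq0$ be a root of $g$, and set
\[
\Lambda:=\Big\{v\in\Z^J:\ \sum_{j\in J}v_j\alpha^j=0\Big\}.
\]
The quotient $\Z^J/\Lambda$ is torsion-free. Once the coefficients outside $J$ are fixed, the event $g\mid f$ is either empty or says that $(\xi_j)_{j\in J}$ lies in a fixed coset of $\Lambda$.

\begin{lemma}
\label{lem:lattice}
The rank $r$ of $\Lambda$ is at most $|J|-\eta d/2$. If $J=\{1,\ldots,n-1\}$ and $d\leq n-1$, then $r=n-1-d$. Moreover, for all $y\in\R^J$ and $\lambda>0$,
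\begin{equation}
\label{coset}
\sum_{v\in y+\Lambda}e^{-\lambda\|v\|_2^2}\leq\vartheta\big(\lambda M(g)^2\big)^r.
\end{equation}
\end{lemma}
\begin{proof}
The number $|J|-r$ is the dimension of the $\Q$-span of the powers $\alpha^j$, $j\in J$. Any $d$ consecutive powers of $\alpha$ form a basis of $\Q(\alpha)$, which gives the second claim. The set $\{0,\ldots,n\}$ is covered by at most $2n/d$ blocks of $d$ consecutive integers. One of these blocks contains at least $\eta d/2$ elements of $J$, which gives the first claim.

Identify $v$ with the polynomial $\sum_jv_jx^j$, and choose a basis $Q_1,\ldots,Q_r$ of $\Lambda$ with strictly increasing degrees. By Gauss's lemma, $Q_i=gp_i$ with $p_i\in\Z[x]$. Subtracting from $Q_i$ a real combination of $Q_1,\ldots,Q_{i-1}$ produces a polynomial $gp$, where $p$ has the same leading coefficient as $p_i$. Hence
\[
\|gp\|_2\geq M(g)M(p)\geq M(g),
\]
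and \eqref{coset} follows from Lemma~\ref{lem:theta} with $\rho=M(g)$.
\end{proof}

We now replace $\mu$ by a discrete Gaussian law, using Fourier analysis in the manner of Hal\'asz \cite{Hal}. Fix $\lambda=\lambda(\eta)$ so large that the law $\gamma(\{a\}):=e^{-\lambda a^2}/\vartheta(\lambda)$ on $\Z$ has variance at most $\eta/4$. Let $\zeta\in\Z^J$ have independent coordinates with law $\gamma$.

\begin{lemma}
\label{lem:compare}
For every $y\in\Z^J$ we have $\PP\big((\xi_j)_{j\in J}\in y+\Lambda\big)\leq\PP(\zeta\in\Lambda)$.
\end{lemma}
\begin{proof}
Write $\hat\mu(t):=\sum_a\mu(\{a\})e^{2\pi\ii at}$, and similarly for $\gamma$. Let $\xi,\xi'$ be independent with law $\mu$. By \eqref{assume}, $\PP(\xi\neq\xi')\geq\eta$. Let $h$ have the law of $\xi-\xi'$ conditioned to be non-zero. Then
\[
1-|\hat\mu(t)|^2\geq\eta\,\EE(1-\cos2\pi ht).
\]
Since $s\leq e^{-(1-s^2)/2}$ for $s\geq0$, Jensen's inequality gives
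\begin{equation}
\label{jensen}
\prod_{j\in J}|\hat\mu(t_j)|\leq\EE\prod_{j\in J}\exp\Big(-\frac\eta2(1-\cos2\pi ht_j)\Big)
\end{equation}
for all $t\in(\R/\Z)^J$. Here the same $h$ appears in every factor.

On the other hand, $1-\cos as\leq a^2(1-\cos s)$ for $a\in\Z$, and $1-s/2\geq e^{-s}$ for $0\leq s\leq1$. By the choice of $\lambda$,
\begin{equation}
\label{gausslower}
\hat\gamma(t)\geq1-\frac\eta4(1-\cos2\pi t)\geq\exp\Big(-\frac\eta2(1-\cos2\pi t)\Big).
\end{equation}

Let $G\subset(\R/\Z)^J$ be the annihilator of $\Lambda$, with its Haar probability measure $\upd t$. The integral $\int_Ge^{2\pi\ii\langle t,v\rangle}\upd t$ equals $1$ for $v\in\Lambda$ and $0$ for the other $v\in\Z^J$. Hence, by \eqref{jensen} and \eqref{gausslower},
\[
\PP\big((\xi_j)_{j\in J}\in y+\Lambda\big)\leq\int_G\prod_{j\in J}|\hat\mu(t_j)|\,\upd t\leq\EE\int_G\prod_{j\in J}\hat\gamma(ht_j)\,\upd t=\PP(h\zeta\in\Lambda),
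\]
where $h$ and $\zeta$ are independent. Since $h\neq0$ and $\Z^J/\Lambda$ is torsion-free, $h\zeta\in\Lambda$ if and only if $\zeta\in\Lambda$.
\end{proof}

\begin{lemma}
Estimate \eqref{single1} holds.
\end{lemma}
\begin{proof}
Write $M:=M(g)\geq1$. Lemmas~\ref{lem:lattice} and~\ref{lem:compare} give
\[
\PP(g\mid f)\leq\frac{\vartheta(\lambda M^2)^r}{\vartheta(\lambda)^{|J|}}.
\]
As $1\leq\vartheta(\lambda M^2)\leq\vartheta(\lambda)$, the right-hand side is bounded both by $\vartheta(\lambda)^{-\eta d/2}$ and by $\big(\vartheta(\lambda M^2)/\vartheta(\lambda)\big)^{\eta n}$. The first bound is $e^{-cd}$. For the second, use $M^2-1\geq2\log M$ to get
\[
\vartheta(\lambda)-\vartheta(\lambda M^2)\geq2e^{-\lambda}\big(1-e^{-2\lambda\log M}\big)\geq c\min\{1,\log M\}.
\]
The second bound is therefore at most $\exp(-cn\min\{1,\log M\})$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}

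Let $c_1$ be the constant in \eqref{single1}, and take $\delta$ from \eqref{count2} with $\varepsilon=c_1/4$. We may assume that $n$ is large. The event $f=0$ has probability at most $(1-\eta)^{\eta n}$, so it suffices to consider primes $g$ of degree at most $n$.

The primes with $e\leq M(g)\leq\delta\sqrt n$ contribute at most
\[
N\big(n,\delta\sqrt n\big)e^{-c_1n}\leq e^{-3c_1n/4}.
\]
For the primes with $1<M(g)<e$, note that $e\leq\delta\sqrt d$ for large $d$. Hence $N(d,e)\leq Ce^{c_1d/4}$ for all $d\geq1$, by \eqref{count2}. Such a prime of degree $d$ divides $f$ with probability at most
\[
\exp\big(-c_1\max\{d,n\ell_n\}\big)\leq e^{-c_1d/2}\,e^{-c_1n\ell_n/2}.
\]
These primes therefore contribute at most $Ce^{-c_1n\ell_n/2}\sum_{d\geq1}e^{-c_1d/4}$. Since $\ell_n\leq1$, this proves \eqref{main1}.

Suppose now that $f\neq0$, that $\|f\|_2\leq\delta^2n$, and that $g_1g_2\mid f$ for nontrivial primes $g_1,g_2$. The cofactor is a non-zero integer polynomial and has measure at least $1$. Thus
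\begin{equation}
\label{mult}
M(g_1)M(g_2)\leq M(f)\leq\|f\|_2,
\end{equation}
and one of the two primes has measure at most $\delta\sqrt n$. So \eqref{main2} follows from \eqref{main1}.

\subsection{Proof of Theorem~\ref{height}}

Assume that $n$ is large. Since $\|f\|_2\leq H\sqrt{n+1}$, by \eqref{main1} and \eqref{mult} it suffices to bound the probability that $f$ is divisible by a prime $g$ whose degree $d$ and measure $M$ satisfy
\[
d\leq n-1,\qquad M>\delta\sqrt n,\qquad M^2\leq H\sqrt{n+1}.
\]
For such a prime, $H/M\geq M/\sqrt{n+1}\geq\delta/2$, and so $\vartheta(M^2/H^2)\leq CH/M$.

The vector $(\xi_j)_{j\in J}$ has squared norm at most $nH^2$, and it takes each value with probability at most $(\eta H)^{-(n-1)}$. We apply \eqref{coset} with $\lambda=H^{-2}$ and $r=n-1-d$, and then use $H\geq M^2/\sqrt{n+1}$. This gives
\[
\PP(g\mid f)\leq\frac{e^n(CH/M)^{n-1-d}}{(\eta H)^{n-1}}\leq C^nH^{-d}M^{-(n-1-d)}\leq C^nn^{d/2}M^{-(n-1+d)}.
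\]

Let $R\geq\delta\sqrt n$. By \eqref{count1} and the inequality $(n/d)^d\leq e^n$,
\[
N(d,2R)\leq\big(CR/\sqrt d\big)^{d+1}\leq C^n\big(R/\sqrt n\big)^{d+1}.
\]
Hence the primes of degree $d$ with $R<M\leq2R$ contribute at most $C^nR^{-(n-2)}$. Summing over $d$ and over $R=2^i\delta\sqrt n$, $i\geq0$, we obtain $C^nn^{-(n-2)/2}$. This is less than $e^{-n}$ for large $n$.

\subsection{Proof of Proposition~\ref{lehmer}}

If $\inf_n\ell_n>0$, the exponential bound follows from \eqref{main2}, because $\|f\|_2\leq\sqrt{n+1}$.

For the converse we use the classical count of values of $0/1$ polynomials at an algebraic number, compare \cite{BV20}. Non-monic primes have measure at least $2$. So let $g$ be a monic nontrivial prime of degree $d$, with roots $\alpha=\alpha_1,\ldots,\alpha_d$. We may write $f=f_1-f_2$, where $f_1$ and $f_2$ are independent uniform $0/1$ polynomials of degree at most $n$. Then $g^2\mid f$ exactly when
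\[
\big(f_1(\alpha),f_1'(\alpha)\big)=\big(f_2(\alpha),f_2'(\alpha)\big).
\]
By the Cauchy--Schwarz inequality this has probability at least $1/S$, where $S$ is the number of possible values of the pair on the left.

Each entry of the pair lies in $\Z[\alpha]$, and its $i$-th conjugate has modulus at most $(n+1)^2\max\{1,|\alpha_i|\}^n$. Since $\Z[\alpha]$ is a lattice in the Minkowski embedding, it has $O_g\big(n^{2d}M(g)^n\big)$ such elements. Therefore
\[
\PP(\mathcal E)\geq\PP(g^2\mid f)\geq c_g\,n^{-4d}M(g)^{-2n}
\]
for some $c_g>0$. If $\PP(\mathcal E)\leq Ce^{-cn}$ for all $n$, letting $n\to\infty$ gives $\log M(g)\geq c/2$.

\subsection{Proof of Theorem~\ref{reducible}}

The cyclotomic factors are handled by the argument of \cite{Kon,BV19}, which we include. We use the Kolmogorov--Rogozin inequality \cite{Rog}: a sum of $s$ independent variables with law $\mu$ as in \eqref{assume} takes any given value with probability at most $Cs^{-1/2}$.

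\begin{lemma}
\label{lem:cyclo}
Under the conditions of Theorem~\ref{reducible}, we have $\sum_{\varphi(m)\geq k}\PP(\Phi_m\mid f)\leq C_kn^{-k/2}$.
\end{lemma}
\begin{proof}
We may assume that $n$ is large in terms of $k$ and $\eta$. As $f\neq0$, only those $m$ with $\varphi(m)\leq n$ contribute. Recall that $\varphi(m)\geq\sqrt{m/2}$. By Proposition~\ref{single}, the terms with $m>\sqrt n$ contribute at most $\sum_{m>\sqrt n}e^{-c\sqrt m}=O(n^{-k/2})$.

Let $m\leq\sqrt n$ and fix $\xi_0$ and $\xi_n$. For $0\leq i<m$, let $S_i$ be the sum of the $\xi_j$ with $j\equiv i\pmod m$. These sums are independent, and each contains at least $n/(4m)$ variables with law $\mu$. If $\omega$ is a primitive $m$-th root of unity, then $\Phi_m\mid f$ means that $\sum_iS_i\omega^i=0$. This equation determines the $S_i$ with $i<\varphi(m)$ in terms of the others. Hence
\[
\PP(\Phi_m\mid f)\leq(Cm/n)^{\varphi(m)/2}.
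\]
The finitely many $m$ with $k\leq\varphi(m)\leq2k$ contribute $O(n^{-k/2})$. At most $2j^2$ integers $m$ have $\varphi(m)=j$, so the remaining terms contribute at most
\[
\sum_{j>2k}2j^2\big(Cn^{-1/2}\big)^{j/2}=O(n^{-k/2}).\qedhere
\]
\end{proof}

A polynomial of degree $n\geq k$ with a cyclotomic factor of degree less than $k$ is reducible. This gives the lower bound in \eqref{red1}. Since $\xi_0\neq0$, a reducible $f$ either has a cyclotomic factor or belongs to $\mathcal E$. The upper bound now follows from Lemma~\ref{lem:cyclo}.

\subsection{Proof of Corollary~\ref{cor}}

In each case $f$ is $\eta$-random for some fixed $\eta$, with $J=\{1,\ldots,n-1\}$.

(1) If the mean is finite, then $\sum_j|\xi_j|=O(n)$ and $\max_j|\xi_j|=o(n)$ in probability. Hence $\|f\|_2=o(n)$ in probability, and we apply \eqref{main2} and \eqref{red1} with $k=1$. If the variance is finite, Markov's inequality gives $\PP(\|f\|_2>\delta^2n)=O(1/n)$, and we take $k=2$.

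(2) Here $f(1)>0$. Replacing $\xi_j$ by $1-\xi_j$ for odd $j<n$ shows that
\[
f(-1)=B-\lfloor n/2\rfloor+1+(-1)^n,
\]
where $B$ is binomial with parameters $n-1$ and $1/2$. By Stirling's formula, $\PP(f(-1)=0)=\sqrt{2/(\pi n)}+O(n^{-3/2})$. Now apply part (1).

(3) By \eqref{main2} and \eqref{red1}, the probability in question is $p_2+O(1/n)$. For even $n$, the integers $f(\pm1)$ are odd, so $p_2=0$. For odd $n$, each of them vanishes with probability $\sqrt{2/(\pi n)}+O(n^{-3/2})$. Both vanish only if the sums of the even-indexed and of the odd-indexed coefficients vanish, which has probability $O(1/n)$.

Finally, let $p=n+1$ be an odd prime number, so that $f\equiv\Phi_p\pmod2$. Suppose that $\Phi_m\mid f$, and let $m'$ be the odd part of $m$. Modulo $2$, the polynomial $\Phi_m$ is a power of $\Phi_{m'}$. An element of order $m'$ in $\overline{\mathbb F}_2^{\,\times}$ is therefore a root of $\Phi_p$, which forces $m'=p$. Then $\deg\Phi_m\geq n$, and $f=\pm\Phi_m$ is irreducible. Thus every reducible $f$ belongs to $\mathcal E$, and \eqref{main2} completes the proof.

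\end{document}
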